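\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Fl}{\mathrm{Fl}\,}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{A particle approximation for the relativistic Vlasov-Maxwell system down to the radius $N^{-1/2}$}
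\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We derive the three-dimensional relativistic Vlasov-Maxwell system from $N$ rigid charges with independent initial data and radius $r_N\ge N^{-\gamma}$, for every $\gamma<\frac12$. The range known before was $\gamma<\frac1{12}$. All trajectories and the electromagnetic field converge uniformly, with explicit rates, and the exponent $\frac12$ is optimal for this statement. For smooth data no a priori bound on the solution is assumed. Weak convergence of the empirical measure alone fails for $\gamma>1$ and remains open for $\frac12\le\gamma\le1$.
\end{abstract}

\section{Introduction}

We study the microscopic origin of the relativistic Vlasov-Maxwell system
\begin{equation}\label{VM}
\begin{split}
&\partial_tf+v(\xi)\cdot\nabla_xf+(E+v(\xi)\times B)\cdot\nabla_\xi f=0,\\
&\partial_tE-\nabla\times B=-j[f],\qquad \nabla\cdot E=\rho[f],\\
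&\partial_tB+\nabla\times E=0,\qquad\qquad \nabla\cdot B=0.
\end{split}
\end{equation}
Here $f(t,x,\xi)\ge0$ is a probability density on $\IR^3\times\IR^3$, and
\[
v(\xi)=\frac{\xi}{\sqrt{1+|\xi|^2}},\qquad \rho[f]=\int f\dd\xi,\qquad j[f]=\int v(\xi)f\dd\xi .
\]
We write $F=(E,B)$ and $|F|=|E|+|B|$.

Since a point charge has infinite self-interaction, the particles are taken to be rigid balls of radius $r_N$ (the Abraham model, see \cite{Spohn}). For a fixed radius, Golse \cite{Golse} obtained a mollified version of \eqref{VM} as $N\to\infty$. Lazarovici \cite{Laz} obtained \eqref{VM} itself for $r_N\to0$ with $r_N\ge N^{-\gamma}$ and $\gamma<\frac1{12}$. His theorem gives propagation of chaos and locally uniform approximation of the fields. It assumes a uniform bound on the charge densities of the mollified equations and has no rate of convergence towards \eqref{VM}. We know of no later improvement of the exponent. The paper \cite{CLPY} combines the mean field limit with a nonrelativistic limit, and \cite{KE} outlines a program based on modified field equations.

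More is known in the electrostatic case. After the work of Hauray and Jabin \cite{HJ} and of Boers and Pickl \cite{BP} on weaker singularities, the Coulomb force was treated with cut-off exponents below $\frac13$ by Lazarovici and Pickl \cite{LP}, below $\frac7{18}$ by Grass \cite{Grass}, and below $\frac5{12}$ by Feistl-Held and Pickl \cite{FP}. The cut-off has recently been removed by Duerinckx and Jabin \cite{DJ} in two dimensions, and by He and Lin \cite{HL} in three dimensions for short times. These results concern instantaneous forces. In the Abraham model the force is retarded and depends on the acceleration of the source, and the particle coordinates alone do not evolve by a volume preserving flow.

We prove the theorem of \cite{Laz} for all $\gamma<\frac12$ and show that it is false for $\gamma\ge\frac12$. The obstruction lies in the statement on the fields. For smooth data we also remove the a priori assumption and obtain a rate of convergence towards \eqref{VM}.

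The proof builds on several earlier ideas. The comparison with mean field trajectories, with different weights on positions and momenta, is that of \cite{BP,LP,Laz}. Forces are averaged over the duration of an encounter as in \cite{HJ}, and encounters are classified by distance and relative velocity as in \cite{Grass,FP}. He and Lin \cite{HL} keep the exact forces inside small groups of particles and use estimates that are uniform over nets of test paths; we do both. The removal of the source acceleration by an integration by parts is a form of the division lemma \cite{GS,BGP}, and a signed impulse identity of this kind is central to \cite{OAI}. The main new ingredient is a family of individual error tolerances, read off from the initial configuration, which follows the effect of slow encounters through all scales.

\subsection{Structure of the paper}
\begin{enumerate}[]
\item Section \ref{S:field} describes the field of one rigid charge. Sections \ref{S:micro} and \ref{S:exist} introduce the dynamics and recall the existence theory.
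\item The results are stated in Section \ref{S:results}. Section \ref{S:cor} collects properties of the mean field flow, and Section \ref{S:strategy} defines the tolerances.
\item All probabilistic estimates are proved in Section \ref{S:lln}. The deterministic estimates of Sections \ref{S:point} and \ref{S:traj} are combined in Section \ref{S:gronwall}.
\item Section \ref{S:limits} proves the negative results, and Section \ref{S:remarks} discusses what is left open.
\end{enumerate}

\section{Field representation}\label{S:field}

Fix $T>0$, $\bar v<1$ and $A>0$. A $C^2$ curve $X$, defined on $[0,T]$ or on an initial part of it, is \emph{admissible} if $|\dot X|\le\bar v$ and $|\ddot X|\le A$. We set $X(t)=X(0)$ for $t<0$. Let $\phi=r^{-3}\phi_1(\cdot/r)$, where $0<r\le1$ and $\phi_1\ge0$ is smooth, even and supported in $\{|x|\le2\}$. Put $G(x)=1/(4\pi|x|)$. We denote by $\cF[X]$ the Maxwell field with charge density $\phi(x-X(t))$, current $\dot X(t)\phi(x-X(t))$ and initial value $(-\nabla G*\phi(\cdot-X(0)),0)$. In this section $\lesssim$ hides constants depending on $T,\bar v,A,\phi_1$ and the kernels involved.

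\subsection{Li\'enard-Wiechert integrals}

A \emph{kernel of order $m$} is a function $k(h,V,u)$, smooth for $h\ne0$ and $|V|,|u|<1$, and homogeneous of degree $-m$ in $h$. The variable $u$ stands for the velocity of the particle on which the field acts, and we take $|u|\le\bar v$. Given $(t,x)$, write
\[
n=\frac h{|h|},\qquad V=\dot X(t-|h|),\qquad \Psi=\phi\bigl(x-h-X(t-|h|)\bigr),
\]
and let $\Psi'$ be $\nabla\phi$ evaluated at the same point as $\Psi$. Define
\begin{align*}
\cT_k[X](t,x,u)&=\int_{\IR^3}\Psi\,k(h,V,u)\dd h,\\
\cR_k[X](t,x,u)&=\int_{|h|<t}\Psi\,\ddot X(t-|h|)\cdot\nabla_Vk\dd h
+\int_{|h|=t}\Psi\,\bigl(k(h,\dot X(0),u)-k(h,0,u)\bigr)\dd S .
\end{align*}
The two parts of $\cR_k$ are the radiation term and the initial shock wave. The map $h\mapsto h+X(t-|h|)-X(t)$ fixes $0$ and is bi-Lipschitz with constants $1\pm\bar v$. With $d=|x-X(t)|+r$, this gives
\begin{equation}\label{basic}
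\int(\Psi+r|\Psi'|)\,|h|^{-m}\dd h\lesssim d^{-m},\qquad m=0,1,2 .
\end{equation}
On the support of $\Psi$ we have $|h|\lesssim d$, and also $|h|\gtrsim d$ if $|x-X(t)|\ge4r$.

\begin{Lemma}\label{L:rep}
There are kernels $k_1,k_1'$ of order $1$ and $k_2,k_2'$ of order $2$, independent of $X$ and $\phi$, such that $\cF[X]=(E,B)$ satisfies
\begin{align}
\cF[X]&=\cT_{k_2}[X]+\cR_{k_1}[X],\label{rep1}\\
E+u\times B&=(\partial_t+u\cdot\nabla_x)\cP[X]+\cQ[X],\qquad \cP:=\cT_{k_1'},\quad\cQ:=\cT_{k_2'}.\label{rep2}
\end{align}
\end{Lemma}

\begin{proof}
The chain rule gives $\nabla_h\Psi=-\Psi'+n\,(V\cdot\Psi')$, hence
\begin{equation}\label{ibp}
\Psi'=-\Bigl(\nabla_h\Psi+\frac{n}{1-n\cdot V}\,V\cdot\nabla_h\Psi\Bigr).
\end{equation}
Let $k$ have order $1$, and write $\equiv$ for equality up to a term $\cT_{k'}$ with $k'$ of order $2$. Insert \eqref{ibp} into $\nabla_x\cT_k=\int\Psi'k\dd h$ and integrate by parts on $\{|h|<t\}$ and on $\{|h|>t\}$. There is no contribution from $h=0$. The terms in which the derivative falls on $V$ combine with the surface terms to give
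\[
\nabla_x\cT_k\equiv-\cR_{nk/(1-n\cdot V)},\qquad
\partial_t\cT_k=-\nabla_x\cdot\cT_{Vk}+\cR_k\equiv\cR_{k/(1-n\cdot V)} .
\]
The retarded potentials are $\cT_k$ with $k=(1,V)/(4\pi|h|)$, which proves \eqref{rep1}. Moreover
\[
(\partial_t+u\cdot\nabla_x)\cT_k\equiv\cR_{(1-n\cdot u)k/(1-n\cdot V)} .
\]
Every kernel of order $1$ has the form appearing on the right, so \eqref{rep2} follows from \eqref{rep1}.
\end{proof}

The shock waves will be measured by
\begin{equation}\label{shock}
S[X](t,x)=\int_{S^2}\phi(x-t\omega-X(0))\dd\omega\lesssim\frac{\one\{||x-X(0)|-t|\le2r\}}{r(t+r)^2}.
\end{equation}

\begin{Lemma}\label{L:kernel}
Let $k$ have order $m\in\{1,2\}$.
\begin{enumerate}[i)]
\item $|\cT_k[X]|\lesssim d^{-m}$ and $|\cF[X]|\lesssim d^{-2}+tS[X]\lesssim r^{-2}$. Both functions are Lipschitz in all their arguments, with constant $\lesssim r^{-3}$.
\item If $m=2$, then $|\nabla_x\cT_k[X]|\lesssim d^{-3}+S[X]$.
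\item Let $X+D$ be admissible, with $D(0)=0$ and $|D(t)|\le d/2$. Then
\[
|\cT_k[X+D]-\cT_k[X]|\lesssim
\begin{cases}
d^{-2}\sup\limits_{t'\le t}\bigl(|D(t')|+(t-t')|\dot D(t')|\bigr),&m=1,\\[1ex]
d^{-3}\sup\limits_{t'\le t}|D(t')|+d^{-2}\sup\limits_{t'\le t}|\dot D(t')|,&m=2.
\end{cases}
\]
This remains true if both integrands are multiplied by $a(t-|h|)$, where $a$ vanishes at negative times and $\|a\|_{W^{1,\infty}(0,t)}\lesssim1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The bounds in i) follow from \eqref{basic} and \eqref{shock}, since $|h|\le T$ in the radiation term. For the time derivatives use $\partial_t\cT_k=-\nabla_x\cdot\cT_{Vk}+\cR_k$ and Maxwell's equations. For ii), use \eqref{basic} if $|x-X(t)|\le4r$. Otherwise integrate by parts with \eqref{ibp}; the surface term is $O(S[X])$.

For iii), differentiate along the admissible curves $X+\kappa D$, $0\le\kappa\le1$, for which $d$ changes by at most a factor $2$. The derivative is
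\[
\int\bigl(-D\cdot\Psi'\,k+\Psi\,\dot D\cdot\nabla_Vk\bigr)\dd h,
\]
with $D$ and $\dot D$ evaluated at $t-|h|$. The second term is bounded by \eqref{basic}, and so is the first if the curve is within $4r$ of $x$ at time $t$. Otherwise we integrate the first term by parts. No surface term appears because $D(0)=0$. As $|h|\le T$ wherever $D\neq0$, the new integrand is $\lesssim\Psi\,(|D||h|^{-m-1}+|\dot D||h|^{-m})$. The factor $a$ does not affect these bounds.
\end{proof}

\subsection{Action and reaction}

\begin{Lemma}\label{L:action}
For admissible curves $X,Y$, with positions and velocities evaluated at time $t$,
\[
\bigl|\cQ[X](t,Y,\dot Y)+\cQ[Y](t,X,\dot X)\bigr|\lesssim r^{-2}|\dot X-\dot Y|+r^{-1}+(t+r)^{-2}.
\]
\end{Lemma}

\begin{proof}
Let $d=|X-Y|+r$. If $t\le Cd$, both terms are $\lesssim d^{-2}\lesssim(t+r)^{-2}$. If $t>Cd$ with $C$ large, only positive retarded times occur. We then interpolate between $X$ and its tangent line at time $t$. In the notation of the last proof, $|D|\lesssim|h|^2$ and $|\dot D|\lesssim|h|$, so \eqref{basic} gives
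\[
\cQ[X](t,Y,\dot Y)=W(Y-X,\dot X,\dot Y)+O(r^{-1}),\qquad W(x,V,u)=\int\phi(x-h+|h|V)\,k_2'(h,V,u)\dd h .
\]
The same holds with $X$ and $Y$ exchanged, and $|\nabla_{V,u}W|\lesssim r^{-2}$ by \eqref{basic}. It remains to see that $W(\cdot,V,V)$ is odd. Identity \eqref{rep2} also holds for a charge moving with velocity $V$ at all real times, and for $u=V$ its first term vanishes. Thus $W(x,V,V)$ is the Lorentz force of such a charge at displacement $x$ from its present position. Its potentials are the convolution of $\phi$ with $(1,V)/\bigl(4\pi\sqrt{(1-|V|^2)|x|^2+(V\cdot x)^2}\bigr)$. They are even in $x$, so the force is odd.
\end{proof}

\section{Microscopic theory (Abraham model)}\label{S:micro}

Fix a radial form factor $\chi\in C_c^\infty(\IR^3)$ with $\chi\ge0$, $\int\chi=1$ and support in the unit ball. Write $r=r_N\le1$ and $\chi_r=r^{-3}\chi(\cdot/r)$. The particles $\zeta_i=(x_i,\xi_i)$, $1\le i\le N$, obey
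\begin{equation}\label{abraham}
\dot x_i=v(\xi_i),\qquad \dot\xi_i=(\chi_r*E^\mu)(t,x_i)+v(\xi_i)\times(\chi_r*B^\mu)(t,x_i).
\end{equation}
The field $F^\mu=(E^\mu,B^\mu)$ solves Maxwell's equations with sources $\chi_r*\rho[\mu_t^N]$ and $\chi_r*j[\mu^N_t]$, where $\mu_t^N=\frac1N\sum_i\delta_{\zeta_i(t)}$. The self-interaction is included. For fields of finite energy the solution exists globally, is unique, and conserves the energy
\begin{equation}\label{energy}
\frac1N\sum_i\sqrt{1+|\xi_i|^2}+\frac12\|E^\mu\|_2^2+\frac12\|B^\mu\|_2^2,
\end{equation}
see \cite{BDD,Golse,Spohn}.

\subsection{The regularized Vlasov-Maxwell system}

The corresponding mean field equation is
\begin{equation}\label{RVM}
\partial_tf^N+v(\xi)\cdot\nabla_xf^N+K^N\cdot\nabla_\xi f^N=0,\qquad K^N=\chi_r*E^N+v(\xi)\times(\chi_r*B^N),
\end{equation}
where $F^N=(E^N,B^N)$ solves Maxwell's equations with sources $\chi_r*\rho[f^N]$ and $\chi_r*j[f^N]$. It is globally well posed \cite{Rein,Golse}. We denote its characteristic flow from time $t'$ to time $t$ by $\varphi^N_{t,t'}$, and write $\varphi^N_{t,0}(z)=(y(t,z),\eta(t,z))$.

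\section{Existence of solutions}\label{S:exist}

\begin{Definition}
An \emph{initial datum} consists of a probability density $f_0\in C^1_c(\IR^6)$ and fields $F_{in}=(E_{in},B_{in})\in C_b^2\cap L^2(\IR^3)$ with $\nabla\cdot E_{in}=\rho[f_0]$ and $\nabla\cdot B_{in}=0$. It is \emph{smooth} if $f_0\in C_c^\infty$ and all derivatives of $F_{in}$ are bounded.
\end{Definition}

We do not ask for compactly supported fields as in \cite{Laz}, since Gauss' law excludes them when the total charge is one.

By Glassey and Strauss \cite{GS}, a classical solution of \eqref{VM} can be continued as long as its momentum support stays bounded. A recent preprint shows that this is always the case.

\begin{Theorem}[{OpenAI, 2026 \cite{OAI}}]\label{T:global}
Every smooth initial datum generates a unique global classical solution of \eqref{VM}. For each finite $T$, the solution is $C^\infty$ on $[0,T]$ and $f$ has compact support in $[0,T]\times\IR^6$.
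\end{Theorem}

We use this theorem only to allow an arbitrary $T$ in Theorem \ref{T:smooth}. Without it, that result holds on every compact interval on which the smooth solution exists.

\section{Statement of the results}\label{S:results}

The initial data of the three dynamics are matched as in \cite{Laz}.

\begin{Definition}\label{D:data}
Given an initial datum, $(f^N,F^N)$ is the solution of \eqref{RVM} with initial value $(f_0,\chi_r*F_{in})$. The points $\zeta_i(0)=z_i$ are independent with law $f_0$, and
\[
E^\mu(0)=\chi_r*E_{in}-\nabla G*\chi_r*\bigl(\rho[\mu_0^N]-\rho[f_0]\bigr),\qquad B^\mu(0)=\chi_r*B_{in}.
\]
\end{Definition}

We write $W_p$ for the Wasserstein distance of order $p$ and set
\[
\Lambda=\Lambda_N=\exp\bigl((\log N)^{2/3}\bigr)=N^{o(1)}.
\]

\begin{Theorem}\label{T:main}
Fix an initial datum and $T>0$, and let $\Lambda_NN^{-1/2}\le r_N\le1$. Suppose that, for all large $N$,
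\begin{equation}\label{H}
\sup_{t\le T}\|F^N(t)\|_{W^{1,\infty}(\IR^3)}\le L .
\end{equation}
For every $c_*>0$ there is a constant $C$ such that, for all large $N$, the following holds with probability at least $1-N^{-c_*}$.
\begin{enumerate}[a)]
\item The errors $D_i=\sup_{t\le T}|\zeta_i(t)-\varphi^N_{t,0}(z_i)|$ satisfy
\[
\max_iD_i\le N^{-1/4},\qquad\Bigl(\frac1N\sum_iD_i^2\Bigr)^{1/2}\le C\Lambda_NN^{-1/2}.
\]
\item For all $p\in[1,\infty]$,
\[
\sup_{t\le T}W_p(\mu^N_t,f^N_t)\le CW_p(\mu_0^N,f_0)+N^{-1/4}.
\]
\item The fields satisfy
\[
\sup_{t\le T}\|F^\mu(t)-F^N(t)\|_{L^\infty(\IR^3)}\le C(\log N)^5\Bigl(\frac{\Lambda_N}{\sqrt N}+\frac1{\sqrt{Nr_N}}+\frac1{Nr_N^2}\Bigr).
\]
\end{enumerate}
\end{Theorem}

The right side in c) tends to zero throughout the stated range of $r_N$. For smooth data, assumption \eqref{H} is not needed.

\begin{Theorem}\label{T:smooth}
Let the initial datum be smooth, and let $r_N\to0$ with $r_N\ge\Lambda_NN^{-1/2}$. Then \eqref{H} holds for every $T$. Statements a)--c) remain true with the solution $(f,F)$ of \eqref{VM} and its flow in place of $(f^N,F^N)$ and $\varphi^N$, if $Cr_N^2$ is added to each right side. In particular, for $p<\infty$, almost surely
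\[
\sup_{t\le T}\Bigl(W_p(\mu_t^N,f_t)+\|F^\mu(t)-F(t)\|_{L^\infty(\IR^3)}\Bigr)\longrightarrow0 .
\]
\end{Theorem}

The last theorem shows what goes wrong for smaller radii.

\begin{Theorem}\label{T:limits}
Fix an initial datum and $T>0$.
\begin{enumerate}[a)]
\item Let $E$ be a $C^1$ vector field with $|\nabla\cdot E|\le M$. For every initial configuration and every $t$,
\[
\sup_{|x-x_1(t)|\le r_N}|E^\mu(t,x)-E(x)|\ge\frac1{4\pi Nr_N^2}-\frac{Mr_N}3 .
\]
Hence locally uniform approximation of the fields requires $Nr_N^2\to\infty$.
\item If $Nr_N\le1$, then
\[
\IE\Bigl[\sup_{t\le T}\frac1N\sum_i|x_i(t)-x_i(0)|\Bigr]\le C\sqrt{Nr_N}.
\]
Hence, if $Nr_N\to0$, then $\mu^N_t$ does not converge to $f_t$ at any time at which $\rho[f_t]\ne\rho[f_0]$.
\end{enumerate}
\end{Theorem}

\begin{Remarks}\mbox{}
\begin{enumerate}[1)]
\item For smooth data and $r_N=N^{-\gamma}$, $\gamma>0$, the conclusion of Theorem \ref{T:smooth} therefore holds if and only if $\gamma<\frac12$.
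\item The hypothesis in \cite{Laz} is a uniform bound on $\rho[f^N]$. It follows from \eqref{H}. Conversely, \eqref{H} is deduced from it in \cite[Section 6]{Laz}, together with $W_p(f_t^N,f_t)\to0$. Theorem \ref{T:main} thus also covers the data of finite regularity considered there.
\item For $r_N=N^{-\gamma}$ the rate in c) is optimal up to logarithms. If $\frac13<\gamma<\frac12$, this is Theorem \ref{T:limits} a). If $0<\gamma<\frac13$, consider a point where $\rho[f_0]>0$. There $E^\mu(0)-E^N(0)$ is an average of $N$ independent centered vectors, bounded by $Cr^{-2}$ and with variance of order $r^{-1}$. By the central limit theorem it has size $(Nr)^{-1/2}$.
\item One has $\IE\,W_1(\mu_0^N,f_0)\le CN^{-1/6}$ \cite{FG}, and no measure with $N$ atoms is closer than $cN^{-1/6}$ to a bounded density on $\IR^6$. For $\Lambda_NN^{-1/2}\le r_N\le N^{-1/12}$, Theorem \ref{T:smooth} thus gives the optimal order for $W_1(\mu^N_t,f_t)$.
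\end{enumerate}
\end{Remarks}

\section{Corollaries from solution theory}\label{S:cor}

From now on $\lesssim$ hides constants that depend only on the initial datum, $\chi$, $T$, $L$ and $c_*$, and $N$ is large.

\begin{Proposition}\label{P:pde}
Let the initial datum be smooth. For small $r$,
\[
\sup_{t\le T}\|F^N(t)-F(t)\|_{W^{1,\infty}}\le Cr^2,
\]
where $C$ depends only on the datum, $\chi$ and $T$. The characteristic flows of \eqref{RVM} and \eqref{VM} differ by at most $Cr^2$ on $[0,T]$.
\end{Proposition}

\begin{proof}
By Theorem \ref{T:global} and Kirchhoff's formula, all spatial derivatives of $F$ are bounded on $[0,T]\times\IR^3$. As $\chi$ is even, $\chi_r*F-F$ and $\chi_r*\chi_r*F-F$ are $O(r^2)$ in every $C_b^k$. Put $g=f^N-f$ and $H=F^N-\chi_r*F$. Both vanish initially, $H$ solves Maxwell's equations with current $\chi_r*j[g]$, and
\[
\partial_tg+v\cdot\nabla_xg+K^N\cdot\nabla_\xi g=-(K^N-K)\cdot\nabla_\xi f,\qquad K=E+v\times B .
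\]
Let $Y=\|g\|_{H^5(\IR^6)}+\|H\|_{H^5(\IR^3)}$. While $Y\le1$, the force $K^N$ is bounded, so $g$ is supported in a fixed compact set. On a fixed neighborhood of this set, $K^N$ is bounded in $H^5$ and $\|K^N-K\|_{H^5}\le C(Y+r^2)$. Since $H^5(\IR^6)\subset W^{1,\infty}$, the standard $H^5$ estimates for the transport equation and for Maxwell's equations give $Y(t)\le C\int_0^t(Y+r^2)$. For small $r$, continuity and Gronwall's inequality yield $Y\le Cr^2$ on $[0,T]$. Both claims follow.
\end{proof}

We now assume \eqref{H}. The vector field $(v(\xi),K^N)$ is then Lipschitz and divergence free on $\IR^6$. Thus $\varphi^N_{t,t'}$ is uniformly bi-Lipschitz and preserves volume, and $f^N_t$ is bounded and supported in a fixed ball. Choose $R$ with $|\eta(t,z)|\le R-1$ for $z\in\supp f_0$, and define admissibility by $\bar v=R/\sqrt{1+R^2}$ and $A=L+1$. The curves $y(\cdot,z)$, $z\in\supp f_0$, are admissible. Their accelerations are uniformly Lipschitz in time, because Maxwell's equations bound $\partial_tF^N$. For every Borel set $U\subset\IR^6$,
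\begin{equation}\label{volume}
\int_U\one\{|x-y(t,z)|\le b\}\,f_0(z)\dd z\lesssim b^3(\diam U)^3,
\end{equation}
since the momenta in $\varphi^N_{t,0}(U)$ lie in a ball of radius $C\diam U$.

For curves on $[0,T]$ let $\dist(X,Y)=\min_t|X(t)-Y(t)|$, and put $b(z,z')=\dist(y(\cdot,z),y(\cdot,z'))$.

\begin{Lemma}[Encounters]\label{L:pass}
Let $z,z'$ lie in a fixed bounded set and let $w=|z-z'|>0$. There is $c_0>0$, depending on this set, with the following properties. Let $X,X'$ be Lipschitz curves on an interval $I\subset[0,T]$ whose positions and velocities differ by at most $c_0w$ from those of $y(\cdot,z)$ and $y(\cdot,z')$, respectively.
\begin{enumerate}[i)]
\item For all $b>0$,
\[
|\{t\in I:|X-X'|\le b\}|\lesssim\frac bw,\qquad\int_I\frac{\dd t}{(|X-X'|+b)^2}\lesssim\frac1{bw}.
\]
\item If $I=[0,T]$, $b\lesssim w$ and $\dist(X,X')\le b/2$, then $|\{t:|X-X'|\le b\}|\gtrsim b/w$.
\end{enumerate}
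Moreover, for $z\in\supp f_0$ and all $b,w>0$,
\begin{equation}\label{hit}
\int\one\{|z'-z|\le w,\ b(z,z')\le b\}\,f_0(z')\dd z'\lesssim w^4b^2 .
\end{equation}
\end{Lemma}

\begin{proof}
For $Y=y(\cdot,z)-y(\cdot,z')$ we have $w\lesssim|Y|+|\dot Y|\lesssim w$ and $|\ddot Y|\lesssim w$. So $[0,T]$ splits into a bounded number of intervals, on each of which either $|Y|\ge cw$ or $\dot Y\cdot e\ge cw$ for a fixed unit vector $e$. For small $c_0$ the same holds for $X-X'$ with $c/2$. This proves the first bound in i), and the second follows by dyadic decomposition. Part ii) holds because the relative speed is $\lesssim w$.

The bound \eqref{hit} is trivial for $b\ge w$. For $b<w$, each $z'$ counted there spends a time $\gtrsim b/w$ within distance $2b$ of $y(\cdot,z)$. By \eqref{volume}, the $f_0$-integral of this time is $\lesssim b^3w^3$.
\end{proof}

\section{Strategy of proof}\label{S:strategy}

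We use the parameters
\[
\ell=\log N,\qquad\alpha=N^{-1/2},\qquad\delta=\Lambda\alpha\le r,\qquad\lambda=\ell^{3/5},\qquad\theta(t)=e^{\lambda(t-T)} .
\]
They satisfy $\ell/\lambda^2=\ell^{-1/5}$ and
\begin{equation}\label{slack}
\ell^c\,e^{\lambda T}\Lambda^{-1/2}\longrightarrow0\quad\text{for every }c .
\end{equation}
We abbreviate $|x|_\delta=|x|+\delta$, $(y_i,\eta_i)=\varphi^N_{t,0}(z_i)$, $w_{ij}=|z_i-z_j|$ and $b_{ij}=b(z_i,z_j)$.

Most particles will stay within $\delta$ of their mean field trajectories. However, Lemma \ref{L:pass} allows an encounter to transfer the momentum $1/(N\delta w_{ij})$, which exceeds $\delta$ for slow pairs. A deflected particle may then meet partners that its mean field trajectory avoids. The following definition anticipates all such sequences of encounters.

\begin{Definition}[Tolerances]\label{D:tol}
Let $\Delta$ be the least number of the form $2^k\delta$ with $\ell\Delta^2\ge\alpha$. The numbers $2\delta,4\delta,\dots,\Delta$ are called \emph{levels}; there are at most $\ell$ of them. Let $\Pi\subset\supp f_0$ be finite. A \emph{chain of level $s_0$} starting at $z^0\in\Pi$ is a sequence $z^0,\dots,z^k$ in $\Pi$, $k\ge1$, together with levels $s_0<\dots<s_{k-1}=s_k$, such that
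\[
0<|z^l-z^{l+1}|\le\alpha/s_l,\qquad b(z^l,z^{l+1})\le\ell s_{l+1},\qquad0\le l<k .
\]
Let $\sigma_\Pi(z)$ be the highest level of a chain starting at $z$, and $\sigma_\Pi(z)=\delta$ if there is none. The \emph{tolerance} of particle $i$ is $\sigma_i=\sigma_{\{z_1,\dots,z_N\}}(z_i)$.
\end{Definition}

The function $\sigma_\Pi(z)$ increases with $\Pi$. For a level $s$, whether $\sigma_\Pi(z)\ge s$ depends only on the points of $\Pi$ within distance $2\alpha/s$ of $z$.

Put $w_*=\alpha/\Delta$, so that $\ell\Delta/4<w_*\le\ell\Delta$. Join $i$ and $j$ if $w_{ij}\le w_*$, and call the connected components \emph{clusters}. We write $i\sim j$ for members of the same cluster, including $i=j$. Since $b_{ij}\le w_{ij}$, every member of a cluster with at least two elements has $\sigma_i=\Delta$.

Let $\mathcal C_i$ be the set of Lipschitz curves $\Gamma$ on $[0,T]$ with $\Gamma(0)=y_i(0)$ and $|\dot\Gamma-\dot y_i|\le\sigma_i$. If $j\not\sim i$, then $w_{ij}>\ell\Delta/4$, so Lemma \ref{L:pass} applies to any two curves from $\mathcal C_i$ and $\mathcal C_j$.

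\begin{Lemma}\label{L:sep}
Let $j\not\sim i$ and $\Gamma\in\mathcal C_i$. If $\dist(\Gamma,y_j)\le\max(\alpha/w_{ij},\sigma_j)$, then $w_{ij}>\alpha/(2\sigma_i)$.
\end{Lemma}

\begin{proof}
Otherwise $2\sigma_i\le\alpha/w_{ij}<\Delta$, and there is a level $s\ge2\sigma_i$ with $s\le\alpha/w_{ij}<2s$. Then $b_{ij}\le T\sigma_i+\max(2s,\sigma_j)\le\ell\max(s,\sigma_j)$. If $\sigma_j\le s$, the pair $z_i,z_j$ is a chain of level $s$. If $\sigma_j>s$, we obtain one by putting $z_i$ in front of a chain of level $\sigma_j$ starting at $z_j$. Both contradict $s>\sigma_i$.
\end{proof}

Let $t_*\le T$ be the largest time such that
\begin{equation}\label{boot}
|\xi_i-\eta_i|\le\sigma_i\theta(t)\quad\text{and}\quad|\dot\xi_i|\le L+1\qquad\text{for all $i$ and all }t\le t_* .
\end{equation}
Our goal is $t_*=T$. On $[0,t_*]$ the curves $x_i$ are admissible. As $v$ is $1$-Lipschitz,
\begin{equation}\label{boot2}
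|\dot x_i-\dot y_i|\le\sigma_i\theta(t),\qquad|x_i-y_i|\le\sigma_i\theta(t)/\lambda .
\end{equation}
We regard $x_i$ as an element of $\mathcal C_i$ by keeping $x_i-y_i$ constant after $t_*$.

From now on $\cF$ is formed with $\phi=\chi_r$, while $\cP$, $\cQ$ and $S$ are formed with $\phi=\chi_r*\chi_r$. Definition \ref{D:data} and the linearity of Maxwell's equations give
\begin{equation}\label{diff}
F^\mu-F^N=\frac1N\sum_j\cF[x_j]-\int\cF[y(\cdot,z)]f_0(z)\dd z .
\end{equation}
Define
\begin{align*}
P&=\frac1N\sum_j\cP[x_j]-\int\cP[y(\cdot,z)]f_0(z)\dd z,&Q&=\int\cQ[y(\cdot,z)]f_0(z)\dd z,\\
q_{ij}(t)&=\cQ[x_j](t,x_i,\dot x_i),&\bar q_{ij}(t)&=\cQ[y_j](t,y_i,\dot y_i).
\end{align*}
By \eqref{diff} and \eqref{rep2}, the equation of motion on $[0,t_*]$ becomes
\begin{equation}\label{motion}
\dot\xi_i=K^N(t,\zeta_i)+\frac1N\sum_{j\sim i,\,j\ne i}q_{ij}+\dot g_i,
\end{equation}
with the \emph{external impulse}
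\begin{equation}\label{g}
g_i(t)=\bigl[P(t',x_i,\dot x_i)\bigr]_{t'=0}^{t}+\int_0^t\Bigl(-\ddot x_i\cdot\nabla_uP+\frac{q_{ii}}N+\frac1N\sum_{j\not\sim i}q_{ij}-Q\Bigr)\dd t' .
\end{equation}
Here $\nabla_uP$ and $Q$ are evaluated at $(t',x_i,\dot x_i)$.

\section{Law of large numbers}\label{S:lln}

Realize $z_1,\dots,z_N$ as the first terms of an infinite independent sample. Let $\Pi$ consist of the first $N'$ terms, where $N'$ is an independent Poisson variable of mean $2N$. Then $\Pi$ is a Poisson process of intensity $2Nf_0$. We discard once and for all the event $N'<N$, which has probability at most $e^{-cN}$. Outside it, $\sigma_i\le\sigma_\Pi(z_i)$.

\begin{Lemma}\label{L:rare}
For $z\in\supp f_0$ and every level $s$, we have $\IP\bigl(\sigma_{\Pi\cup\{z\}}(z)\ge s\bigr)\lesssim\ell^2\alpha^2/s^2$.
\end{Lemma}

\begin{proof}
Among the chains of highest level starting at $z$, take a shortest one. Its points are distinct. Indeed, suppose $z^l=z^{l'}$ with $l'\ge l+2$. If $l'<k$, delete $z^l,\dots,z^{l'-1}$ and their levels. If $l'=k$, replace $z^l,\dots,z^k$ by the pair $z^k,z^{k-1}$ with levels $s_k,s_k$. In both cases we get a chain from $z$ that is shorter if $l\ge1$ and of higher level if $l=0$.

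By \eqref{hit} and $N=\alpha^{-2}$, the expected number of chains from $z$ with distinct points and prescribed levels is at most
\[
\prod_{l=0}^{k-1}CN\Bigl(\frac\alpha{s_l}\Bigr)^4(\ell s_{l+1})^2=\frac{C\ell^2\alpha^2}{s_0^2}\prod_{l=0}^{k-2}\frac{C\ell^2\alpha^2}{s_l^2}\le\frac{C\ell^2\alpha^2}{s_0^2}\Bigl(\frac{C\ell^2}{\Lambda^2}\Bigr)^{k-1}.
\]
Given $s_0$ and $k$, there are at most $\ell^{k-1}$ choices of levels. Sum over $k\ge1$ and $s_0\ge s$.
\end{proof}

\begin{Lemma}\label{L:sums}
Let $\tau:\supp f_0\to[0,\tau_*]$ be measurable and $H\ge\ell^2$. Each of the following holds except with probability $Ce^{-H}$.
\begin{enumerate}[i)]
\item $\sum_j\tau(z_j)\le2N\int\tau f_0+H\tau_*$.
\item If $s$ is a level and $\int_U\tau f_0\le M(\diam U)^3$ for all Borel sets $U$, then
\[
\sum_{j:\,\sigma_j\ge s}\tau(z_j)\lesssim H\Bigl(\frac M{s^2}+\ell^2\tau_*\Bigr).
\]
\end{enumerate}
\end{Lemma}

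\begin{proof}
Part i) is the exponential Markov inequality with $e^x\le1+2x$ on $[0,1]$. For ii), tile $\IR^6$ by cubes $U$ of side $\alpha/s\le1$. Only polynomially many of them meet $\supp f_0$. Let
\[
Y_U=\sum_{z\in\Pi\cap U}\tau(z)\one\{\sigma_\Pi(z)\ge s\}\le Y_U'=\sum_{z\in\Pi\cap U}\tau(z),\qquad M_*=C\Bigl(\frac M{s^2}+\ell^2\tau_*\Bigr).
\]
We have $N\int_U\tau f_0\lesssim NM(\alpha/s)^3\le M/s^2$. For large $C$, the formula for exponential moments of a Poisson process therefore gives $\IE e^{Y_U'/\tau_*}\le e^{M_*/(4\tau_*)}$. Hence
\[
\IE\bigl[e^{Y_U/M_*};\,Y_U>M_*\bigr]\le e^{-M_*/(2\tau_*)}\,\IE e^{Y_U'/\tau_*}\le e^{-\ell^2},
\]
and so $\IE e^{Y_U/M_*}\le1+2\IE Y_U/M_*+e^{-\ell^2}$.

Divide the cubes into $6^6$ classes according to their coordinates modulo $6$. Within a class the $Y_U$ depend on disjoint parts of $\Pi$ and are independent. Markov's inequality shows that their sum is at most $2\sum_U\IE Y_U+HM_*$, except with probability $2e^{-H}$. Finally, the Mecke formula and Lemma \ref{L:rare} give $\sum_U\IE Y_U\lesssim\ell^2M/s^2$.
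\end{proof}

Let $\mathcal I$ be the partition of $[0,T]$ into $\lceil\lambda T\rceil$ equal intervals. For a functional $\mathcal A$ of curves, write $\Fl\mathcal A=\frac1N\sum_j\mathcal A[y_j]-\int\mathcal A[y(\cdot,z)]f_0\dd z$.

\begin{Proposition}[Good initial conditions]\label{P:good}
There is $m_0=m_0(c_*)$ such that, with probability at least $1-N^{-c_*}$, the following holds for all $t\le T$, $x\in\IR^3$, $|u|\le\bar v$, all $i$ and all levels $s$.
\begin{enumerate}[(G1)]
\item Every cluster has at most $m_0$ elements.
\item For $b\ge\delta$,
\[
\#\{j:|x-y_j(t)|\le b\}\lesssim Nb^3+\ell^2,\qquad\#\{j:\sigma_j\ge s,\ |x-y_j(t)|\le b\}\lesssim\ell^4\Bigl(\frac{b^3}{s^2}+1\Bigr).
\]
\item Let $\Gamma\in\mathcal C_i$, $N^{-1}\le b\le N$, $w_*\le w_-\le w_+\le N$, and $I\in\mathcal I$ or $I=[0,T]$. Put
\[
\tau_j=|\{t'\in I:|\Gamma(t')-y_j(t')|\le b\}|\;\one\{w_-\le w_{ij}\le w_+\}.
\]
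Then
\begin{align}
\frac1N\sum_j\tau_j&\lesssim b^3w_+^3|I|+\ell^2\,\frac{b+\sigma_i}{Nw_-},\label{occ1}\\
\frac1N\sum_{j:\,\sigma_j\ge s}\tau_j&\lesssim\ell^4\,\frac{b+\sigma_i}N\Bigl(\frac{b^2}{s^2}+\frac1{w_-}\Bigr).\label{occ2}
\end{align}
\item We have
\[
|\Fl\cP|+|\Fl\nabla_u\cP|\lesssim\ell\alpha,\qquad|\Fl\cF|\lesssim\frac\ell{\sqrt{Nr}}+\frac{\ell^2}{Nr^2},\qquad\frac1N\sum_jS[y_j]\lesssim1+\frac{\ell^2}{Nr(t+r)^2}.
\]
\item We have
\[
\Bigl|\int_0^t\Bigl(\frac1N\sum_{j:\,b_{ij}w_{ij}>\alpha}\bar q_{ij}-Q(t',y_i,\dot y_i)\Bigr)\dd t'\Bigr|\lesssim\ell^2\alpha .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
(G1) A larger cluster contains $m_0$ points within distance $m_0w_*$ of a further point. This has probability at most $N(CNm_0^6w_*^6)^{m_0}$, and $Nw_*^6\lesssim\ell^3N^{-1/2}$.

(G2) Apply Lemma \ref{L:sums} with $H=\ell^2$ to $\tau(z)=\one\{|x-y(t,z)|\le b\}$, using \eqref{volume}. After enlarging $b$ by a fixed factor, polynomially many choices of $(t,x,b)$ suffice.

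(G3) Fix a deterministic $N^{-2}$-net of $\supp f_0$. For each possible tolerance $\sigma$, the $\sigma$-Lipschitz maps $[0,T]\to\IR^3$ vanishing at $0$ contain a $b$-net for the supremum norm with at most $\exp(C(1+\sigma/b))$ elements. Thus $\Gamma$ lies within $2b$ of a curve $\Gamma_*=y(\cdot,z_*)+D_*$, with $z_*$ and $D_*$ from these nets and $|z_*-z_i|\le N^{-2}$. It follows that $\tau_j\le\tau(z_j)$, where
\[
\tau(z)=|\{t'\in I:|\Gamma_*(t')-y(t',z)|\le3b\}|\;\one\{w_-/2\le|z-z_*|\le2w_+\}.
\]
We may assume that $b$ and $w_\pm$ are rounded to powers of two. Since $w_-\gtrsim\ell\sigma$, Lemma \ref{L:pass} gives $\tau\lesssim b/w_-$. By \eqref{volume}, $\int\tau f_0\lesssim b^3w_+^3|I|$, and the hypothesis of Lemma \ref{L:sums} ii) holds with $M=Cb^3$. Apply that lemma with $H=\ell^2(1+\sigma/b)$. The failure probabilities, summed over all nets and parameters, are at most $N^Ce^{-\ell^2/2}$.

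(G4) We use Bernstein's inequality. For independent, identically distributed variables bounded by $M_1$ and with second moment at most $M_2$, the average differs from the mean by $\lesssim\ell\sqrt{M_2/N}+\ell^2M_1/N$, except with probability $Ce^{-\ell^2}$. By Lemma \ref{L:kernel}, \eqref{shock} and the bound on $\rho[f^N]$, we may take $(M_1,M_2)=C(r^{-1},1)$ for $\cP$ and $\nabla_u\cP$, and $(M_1,M_2)=C(r^{-2},r^{-1})$ for $\cF$. For $S$, whose mean is bounded, use Lemma \ref{L:sums} i). All these functions have Lipschitz constants bounded by a power of $N$, and they are $O(1/N)$ for $|x|\ge N$. A grid of polynomial size gives uniformity.

(G5) Condition on $z_i$. By Lemmas \ref{L:kernel} and \ref{L:pass}, for $j\neq i$,
\begin{equation}\label{kick}
\int_0^T|\bar q_{ij}|\dd t\lesssim\frac1{(b_{ij}+\delta)w_{ij}}.
\end{equation}
The variables $\one\{b_{ij}w_{ij}>\alpha\}\int_0^t\bar q_{ij}$ are therefore bounded by $C/\alpha$. By \eqref{hit}, their second moment is $\lesssim\sum_{b,w}w^4b^2/(bw)^2\lesssim\ell$, the sum running over dyadic $\delta\le b\lesssim1$ and $w\lesssim1$. The indicator changes the mean by $\lesssim\sum_ww^4(\alpha/w)^2/(\delta w)\lesssim\alpha$. Without it, the mean is $\int_0^tQ(t',y_i,\dot y_i)\dd t'=O(1)$. Bernstein's inequality and a union bound over $i$ and a grid of times finish the proof.
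\end{proof}

Up to the end of Section \ref{S:gronwall} we fix a configuration satisfying (G1)--(G5). By (G4), the inequalities \eqref{boot} hold strictly at $t=0$.

\section{Pointwise estimates}\label{S:point}

For given $(t,x)$ let $J=\{j:\sigma_j>\delta,\ |x-y_j(t)|\le\sigma_j\}$ and $d_j=|x-y_j(t)|+r$. By \eqref{boot2}, Lemma \ref{L:kernel} iii) applies to $X=y_j$ and $D=x_j-y_j$ whenever $j\notin J$ and $t\le t_*$.

\begin{Lemma}\label{L:point}
Uniformly in $(t,x)$, we have $\#J\lesssim\ell^5$ and
\[
\frac1N\sum_j\frac1{|x-y_j|_\delta^2}\lesssim1,\qquad
\frac1N\sum_{j\notin J,\ \sigma_j>\delta}\frac{\sigma_j}{d_j^2}\lesssim\alpha,\qquad
\frac1N\sum_{j\notin J}\frac{\sigma_j}{d_j^3}\lesssim\ell\delta+\frac{\ell^5}{Nr^2}.
\]
\end{Lemma}

\begin{proof}
Use (G2) and dyadic shells of radius $b$. Only $b\lesssim1$ is needed, because all $y_j$ lie in a fixed ball. Each level contributes $\lesssim\ell^4$ elements to $J$. The first sum is $\lesssim1+\ell^2/(N\delta^2)$. The second is
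\[
\lesssim\frac{\ell^4}N\sum_s\sum_{b\ge s}\Bigl(\frac bs+\frac s{b^2}\Bigr)\lesssim\frac{\ell^4}{N\delta}\le\alpha .
\]
In the third sum, the terms with $\sigma_j=\delta$ give $\lesssim\delta\sum_{b\ge r}(1+\ell^2/(Nb^3))\lesssim\ell\delta+\ell^2/(Nr^2)$. The others give
\[
\lesssim\frac{\ell^4}N\sum_s\sum_{b\ge s}\Bigl(\frac1s+\frac s{br^2}\Bigr)\lesssim\alpha+\frac{\ell^5}{Nr^2}.\qedhere
\]
\end{proof}

\begin{Proposition}\label{P:field}
For $t\le t_*$,
\begin{align}
\mathcal E(t):=\|F^\mu(t)-F^N(t)\|_\infty&\lesssim\ell\delta+\frac\ell{\sqrt{Nr}}+\frac{\ell^5}{Nr^2},\label{fieldbound}\\
\sup_{x,u}\bigl(|P|+|\nabla_uP|\bigr)&\lesssim\delta\theta(t)/\lambda.\label{Pbound}
\end{align}
\end{Proposition}

\begin{proof}
By \eqref{diff}, $F^\mu-F^N=\Fl\cF+\frac1N\sum_j(\cF[x_j]-\cF[y_j])$. The first term is bounded by (G4), and the indices in $J$ contribute $\lesssim\ell^5/(Nr^2)$. For $j\notin J$ we use \eqref{rep1}. The shock waves of $x_j$ and $y_j$ coincide. In the radiation term of $x_j$ we first replace $\ddot x_j$ by $\ddot y_j$, noting that $|\ddot x_j-\ddot y_j|\lesssim\mathcal E+\sigma_j$. We then apply Lemma \ref{L:kernel} iii) with the components of $\ddot y_j$ as weights $a$. This gives
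\[
|\cF[x_j]-\cF[y_j]|\lesssim\frac{\sigma_j}{d_j^3}+\frac{\sigma_j}{d_j^2}+\int_{|h|<t}\Psi\,\frac{\mathcal E(t-|h|)}{|h|}\dd h,
\]
where $\Psi$ is formed with $x_j$.

The function $\mathcal E$ is bounded on $[0,t_*]$ by Lemma \ref{L:kernel} i). For $\nu\ge1$ let $\mathcal E_*=\sup_{t\le t_*}e^{-\nu t}\mathcal E(t)$. Since $e^{-\nu|h|}\le1/(\nu|h|)$, the last integral is $\lesssim\nu^{-1}e^{\nu t}\mathcal E_*d_j^{-2}$. Summing with Lemma \ref{L:point}, we bound $\mathcal E_*$ by a constant times the right side of \eqref{fieldbound}, plus $C\mathcal E_*/\nu$. A large fixed $\nu$ proves \eqref{fieldbound}.

Similarly, $P=\Fl\cP+\frac1N\sum_j(\cP[x_j]-\cP[y_j])$. For $D=x_j-y_j$, \eqref{boot2} gives
\[
\sup_{t'\le t}\bigl(|D(t')|+(t-t')|\dot D(t')|\bigr)\le2\sigma_j\theta(t)/\lambda .
\]
By Lemmas \ref{L:kernel} and \ref{L:point}, the indices with $\sigma_j=\delta$ contribute $\lesssim\delta\theta/\lambda$. The other indices outside $J$ contribute $\lesssim\alpha$, and those in $J$ contribute $\lesssim\ell^5/(Nr)\le\alpha$. Now use (G4) and $\ell\alpha\le\delta\theta/\lambda$, which follows from \eqref{slack}. The kernel of $\nabla_uP$ also has order $1$, so the same proof applies to it.
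\end{proof}

\section{Estimates along trajectories}\label{S:traj}

\subsection{Controlling close encounters}

Fix $i$. An index $j\not\sim i$ is \emph{exceptional} if, for $\Gamma=x_i$ or for $\Gamma=y_i$, one of the following holds:
\begin{enumerate}[(E1)]
\item $\dist(\Gamma,y_j)\le\alpha/w_{ij}$;
\item $\sigma_j>\delta$ and $\dist(\Gamma,y_j)\le\sigma_j$.
\end{enumerate}
The remaining indices $j\not\sim i$ are \emph{ordinary}.

\begin{Lemma}\label{L:exc}
We have
\[
\frac1N\sum_{j\text{ exceptional}}\int_0^{t_*}\bigl(|q_{ij}|+|\bar q_{ij}|\bigr)\dd t\lesssim\frac{\ell^5\sigma_i}\Lambda .
\]
\end{Lemma}

\begin{proof}
By Lemma \ref{L:pass} i), each integral is $\lesssim1/(\delta w_{ij})$. It thus suffices to prove, for each of the two curves $\Gamma$, that $\frac1N\sum w_{ij}^{-1}\lesssim\ell^5\alpha\sigma_i$, the sum running over the indices $j\not\sim i$ with (E1) or (E2). By Lemma \ref{L:sep}, all of them satisfy $w_{ij}>\alpha/(2\sigma_i)$.

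Consider the indices with (E1) and $w\le w_{ij}<2w$, where $w=2^kw_*\lesssim1$. Put $b=2\alpha/w$. If there is such an index, then $b\lesssim\sigma_i\le w$. By Lemma \ref{L:pass} ii), each of them spends a time $\gtrsim b/w_{ij}$ within distance $b$ of $\Gamma$. So \eqref{occ1} gives
\[
\frac1N\sum w_{ij}^{-1}\lesssim b^2w^3+\ell^2\,\frac{b+\sigma_i}{Nbw}\lesssim\ell^2\alpha\sigma_i .
\]
There are $O(\ell)$ values of $w$.

Next consider the indices with (E2) but not (E1), and with $\sigma_j=s$. They satisfy $w_{ij}>\alpha/s$ as well. We can therefore apply \eqref{occ2} with $b=2s$ and with $w_-\ge w_*$ such that $1/w_-\lesssim\min(s,\sigma_i)/\alpha$. Using Lemma \ref{L:pass} ii) again,
\[
\frac1N\sum w_{ij}^{-1}\lesssim\ell^4\,\frac{s+\sigma_i}{Ns}\Bigl(1+\frac{\min(s,\sigma_i)}\alpha\Bigr)\lesssim\ell^4\alpha\sigma_i .
\]
Summing over the levels completes the proof.
\end{proof}

\subsection{Controlling the external impulse}

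\begin{Proposition}\label{P:impulse}
For all $i$ and $t\le t_*$, we have $|g_i(t)|\lesssim\ell^{-1/5}\sigma_i\theta(t)$.
\end{Proposition}

\begin{proof}
Call a term \emph{negligible} if it is $\lesssim\ell^c\sigma_i/\Lambda$ for a fixed $c$. This includes terms of size $\ell^c\alpha$. By \eqref{slack}, negligible terms satisfy the claimed bound.

\emph{Step 1: reduction to ordinary indices.} In \eqref{g}, the terms containing $P$ are $\lesssim\sigma_i\theta/\lambda$ by \eqref{Pbound}. Lemma \ref{L:action} with $X=Y=x_i$ gives $\frac1N\int|q_{ii}|\lesssim1/(Nr)$, which is negligible. By Lemma \ref{L:kernel} and the bound on $\rho[f^N]$, we have $|\nabla_xQ|\lesssim\ell$ and $|\nabla_uQ|\lesssim1$. Hence replacing $Q(t',x_i,\dot x_i)$ by $Q(t',y_i,\dot y_i)$ costs $\lesssim(\ell\lambda^{-2}+\lambda^{-1})\sigma_i\theta(t)$.

Now apply (G5). The sum there contains all ordinary indices. Its other indices are either exceptional or belong to the cluster of $i$. By Lemma \ref{L:exc}, all exceptional terms are negligible. There are at most $m_0$ cluster terms, each $\lesssim1/(N\alpha)=\alpha$ by \eqref{kick}. It remains to bound
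\[
\frac1N\sum_{j\text{ ordinary}}\int_0^t|q_{ij}-\bar q_{ij}|\dd t' .
\]

\emph{Step 2: a single pair.} Put $\varepsilon=\varepsilon(t')=\sigma_i\theta(t')/\lambda$ and
\[
\Phi_\varepsilon(x)=\frac{\varepsilon}{|x|_\delta^2\,(|x|_\delta+\varepsilon)},
\]
which increases with $\varepsilon$. We claim that for ordinary $j$
\begin{equation}\label{pair}
\begin{split}
|q_{ij}-\bar q_{ij}|\lesssim{}&\Phi_\varepsilon(x_i-y_j)+\Phi_\varepsilon(y_i-y_j)+\one\{\sigma_j>\delta\}\frac{\sigma_j}{|x_i-y_j|^3}\\
&+\frac{\sigma_i\theta}{|x_i-y_j|_\delta^2}+\varepsilon\int_0^1S[y_j]\bigl(t',y_i+\kappa(x_i-y_i)\bigr)\dd\kappa .
\end{split}
\end{equation}
First replace the source $x_j$ by $y_j$. Lemma \ref{L:kernel} iii) applies because (E2) fails. If $\sigma_j>\delta$, the error is bounded by the third term, since all distances are bounded. If $\sigma_j=\delta$, it is bounded by the first and fourth terms, since $\delta\theta/\lambda\le\min(\varepsilon,\delta)$. Next replace $u=\dot x_i$ by $\dot y_i$, which costs the fourth term. Finally move the point of evaluation from $x_i$ to $y_i$. If $|y_i-y_j|_\delta\ge2\varepsilon$, Lemma \ref{L:kernel} ii) bounds the error by the second and fifth terms. Otherwise $|x_i-y_j|_\delta\le3\varepsilon$, and Lemma \ref{L:kernel} i) bounds the two values separately by the first two terms. This proves \eqref{pair}.

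\emph{Step 3: summation.} By Lemma \ref{L:point} and (G4), the last two terms of \eqref{pair} contribute $\lesssim\sigma_i\theta(t)/\lambda$ after averaging over $j$ and integrating in time.

Let $\Gamma$ be $x_i$ or $y_i$. If an ordinary $y_j$ comes within distance $b$ of $\Gamma$, then $w_{ij}>\alpha/b$, because (E1) fails. So we may use (G3) with $w_-=\max(\alpha/b,w_*)$ and $w_+\lesssim1$. For $I\in\mathcal I$ let $\varepsilon_I=\max_I\varepsilon\le\sigma_i$. Summing \eqref{occ1} over dyadic $\delta\le b\lesssim1$ gives
\begin{align*}
\frac1N\sum_{j\text{ ordinary}}\int_I\Phi_\varepsilon(\Gamma-y_j)\dd t'
&\lesssim\sum_b\frac{\varepsilon_I}{b^2(b+\varepsilon_I)}\bigl(b^3|I|+\ell^2\alpha b\,(b+\sigma_i)\bigr)\\
&\lesssim\ell\,\varepsilon_I|I|+\ell^2\sigma_i/\Lambda .
\end{align*}
Here we used $\varepsilon_I(b+\sigma_i)\le\sigma_i(b+\varepsilon_I)$. The intervals $I$ have length at most $1/\lambda$, so the sum over those meeting $[0,t]$ is $\lesssim\ell\lambda^{-2}\sigma_i\theta(t)$ plus a negligible term.

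For the third term of \eqref{pair}, fix the level $s=\sigma_j$. Only distances above $s$ occur. By \eqref{occ2}, the shell of radius $b\ge s$ contributes
\[
\lesssim\frac s{b^3}\,\ell^4\,\frac{b+\sigma_i}N\Bigl(\frac{b^2}{s^2}+\frac b\alpha\Bigr)
=\ell^4\Bigl(1+\frac{\sigma_i}b\Bigr)\Bigl(\frac{\alpha^2}s+\frac{\alpha s}b\Bigr)\lesssim\frac{\ell^4\sigma_i}\Lambda .
\]
The sum over the $O(\ell^2)$ pairs $(s,b)$ is negligible.
\end{proof}

\subsection{Controlling clusters}

Inside a cluster we have no lower bound on relative velocities. While the particles stay close in phase space, their mutual forces nearly cancel in the motion of the barycenter. Once they separate, the remaining impulse between the parts is small.

\begin{Lemma}\label{L:cluster}
For every $m\le m_0$ there is a constant $C_m$ with the following property. Let $\Sigma$ be a set of at most $m$ indices, let $[t_0,t_1]\subset[0,t_*]$, and let $\beta\ge(N\delta)^{-1/2}$. Suppose that on this interval
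\[
\dot\xi_i=K^N(t,\zeta_i)+\frac1N\sum_{j\in\Sigma\setminus\{i\}}q_{ij}+\dot{\tilde g}_i,\qquad i\in\Sigma,
\]
where each $\tilde g_i$ has oscillation at most $\beta$. Then
\[
|\zeta_i(t)-\varphi^N_{t,t_0}(\zeta_i(t_0))|\le C_m\beta\qquad\text{for }i\in\Sigma,\ t\in[t_0,t_1].
\]
For $m=1$ no lower bound on $\beta$ is needed.
\end{Lemma}

\begin{proof}
The case $m=1$ is Gronwall's inequality. We proceed by induction. Let $M\ge1$ be a large constant. Let $t'$ be the first time in $[t_0,t_1]$ at which $\{\zeta_i:i\in\Sigma\}$ has diameter at least $M\beta$, and $t'=t_1$ if there is none.

Suppose $t'>t_0$. On $[t_0,t']$ the diameter is at most $M\beta$, and Lemma \ref{L:action} gives
\[
\frac1N\int_{t_0}^{t'}|q_{ij}+q_{ji}|\dd t\lesssim\frac{M\beta}{Nr^2}+\frac1{Nr}\lesssim M\beta .
\]
The barycenter of the $\zeta_i$ therefore satisfies the integrated characteristic equation up to an error $O(M\beta)$. By Gronwall's inequality and the bound on the diameter, each $\zeta_i$ stays within $O(M\beta)$ of $\varphi^N_{t,t_0}(\zeta_i(t_0))$ up to time $t'$.

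Suppose $t'<t_1$. At time $t'$ we can split $\Sigma$ into two nonempty parts whose distance in phase space is at least $M\beta/m$. Let $t''\le t_1$ be maximal such that, for every $i\in\Sigma$,
\begin{equation}\label{cross}
\frac1N\sum_{j\text{ in the other part}}\int_{t'}^{t''}|q_{ij}|\dd t\le\beta .
\end{equation}
Absorb these forces into $\tilde g_i$ and apply the induction hypothesis to each part. On $[t',t'']$, every $\zeta_i$ stays within $2C_{m-1}\beta$ of $\varphi^N_{t,t'}(\zeta_i(t'))$. These characteristics start in a fixed bounded set, and those from different parts start at distance $\gtrsim M\beta/m$. If $M$ is large in terms of $m$ and $C_{m-1}$, Lemma \ref{L:pass} i) applies. It bounds the left side of \eqref{cross} by
\[
\frac{Cm^2}{N\delta M\beta}\le\frac{Cm^2}M\,\beta<\beta .
\]
Hence $t''=t_1$. The Lipschitz bound on the flow joins the estimates before and after $t'$.
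\end{proof}

\section{A Gronwall argument}\label{S:gronwall}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $t\le t_*$. By Proposition \ref{P:impulse}, the oscillation of $g_i$ on $[0,t]$ is at most $\beta=C\ell^{-1/5}\sigma_i\theta(t)$. If the cluster of $i$ has at least two elements, all of them have tolerance $\Delta\ge(\alpha/\ell)^{1/2}$. In that case $\beta\ge(\alpha/\Lambda)^{1/2}=(N\delta)^{-1/2}$ by \eqref{slack}. Thus Lemma \ref{L:cluster} applies to \eqref{motion} for every cluster, and for large $N$
\begin{equation}\label{final}
|\zeta_i(t)-\varphi^N_{t,0}(z_i)|\le C\ell^{-1/5}\sigma_i\theta(t)\le\tfrac12\sigma_i\theta(t).
\end{equation}
Since $Nr^2\ge\Lambda^2$, the right side of \eqref{fieldbound} tends to zero, so that $|\dot\xi_i|\le L+\frac12$ on $[0,t_*]$. Both inequalities in \eqref{boot} are therefore strict at $t_*$, and $t_*=T$ by continuity.

Part c) is now \eqref{fieldbound}. By \eqref{final}, $D_i\le\sigma_i\le\Delta\le N^{-1/4}$. By (G2) with $b$ a large constant, $\#\{j:\sigma_j\ge s\}\lesssim\ell^4/s^2$ for every level $s$. Hence
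\[
\frac1N\sum_i\sigma_i^2\le\delta^2+\frac{C\ell^5}N\le2\delta^2,
\]
which proves a). For b), the measure $\mu_t^N$ is within $\max_iD_i$ of $\varphi^N_{t,0}\#\mu_0^N$ in every $W_p$. Moreover $f_t^N=\varphi^N_{t,0}\#f_0$, and the flow is uniformly Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:smooth}]
Proposition \ref{P:pde} gives \eqref{H} and bounds the differences of the fields and of the flows by $C r_N^2$. Combine this with Theorem \ref{T:main}. Almost sure convergence follows from the Borel-Cantelli lemma with $c_*=2$ and from the almost sure convergence of $\mu^N_0$ to the compactly supported density $f_0$.
\end{proof}

\section{Smaller radii}\label{S:limits}

\begin{proof}[Proof of Theorem \ref{T:limits}]
a) The ball of radius $r$ about $x_1(t)$ contains a charge of at least $1/N$. By Gauss' law, the flux of $E^\mu-E$ through its boundary is at least $1/N-\frac{4\pi}3Mr^3$. Divide by $4\pi r^2$.

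b) Let $E_\perp$ be the divergence free part of $E^\mu$, and let $U=\chi_r*\chi_r*G\ge0$. The gradient part of $E^\mu$ has energy $\frac1{2N^2}\sum_{i,j}U(x_i-x_j)$, in which the terms $i=j$ are constant. By conservation of \eqref{energy},
\[
\mathcal H=\frac1N\sum_i\sqrt{1+|\xi_i|^2}+\frac12\|E_\perp\|_2^2+\frac12\|B^\mu\|_2^2+\frac1{2N^2}\sum_{i\ne j}U(x_i-x_j)
\]
is independent of time. Definition \ref{D:data} gives $\IE\mathcal H\lesssim1$. Let $\mathcal N(t)$ be the number of pairs $i\neq j$ with $|x_i-x_j|\le4r$. Since $U\gtrsim1/r$ at such distances, $\mathcal N\lesssim N^2r\mathcal H$.

Fix $t$ and choose unit vectors $u_i$ with $u_i\cdot(x_i(t)-x_i(0))=|x_i(t)-x_i(0)|$. Let $\vartheta$ be a smooth function equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|\le2\}$. The field $\Theta_i=\frac12\nabla\times(\vartheta(x)\,u_i\times x)$ is divergence free and equals $u_i$ on the unit ball. Put $\Theta(t',x)=\sum_i\Theta_i((x-x_i(t'))/r)$. Then
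\[
\int(\chi_r*j[\mu^N])\cdot\Theta\dd x=\frac1N\sum_iu_i\cdot\dot x_i+O\Bigl(\frac{\mathcal N}N\Bigr),\qquad\|\Theta\|_2^2+\|\nabla_{t',x}\Theta\|_2^2\lesssim r(N+\mathcal N).
\]
By Maxwell's equations, the integral of the left side of the first identity over $[0,t]$ equals
\[
\int_0^t\!\!\int\bigl(B^\mu\cdot\nabla\times\Theta+E_\perp\cdot\partial_{t'}\Theta\bigr)\dd x\dd t'-\Bigl[\int E_\perp\cdot\Theta\dd x\Bigr]_0^t .
\]
The Cauchy-Schwarz inequality now yields, uniformly in $t\le T$,
\[
\frac1N\sum_i|x_i(t)-x_i(0)|\lesssim\sqrt{Nr\mathcal H}+Nr\mathcal H .
\]
Taking expectations proves the bound. If $Nr_N\to0$, it follows that $\rho[\mu_t^N]$ converges weakly in probability to $\rho[f_0]$ for every $t$.
\end{proof}

\section{Concluding remarks}\label{S:remarks}

For the joint approximation of particles and fields, the critical radius is $N^{-1/2}$ up to the factor $\Lambda_N=N^{o(1)}$. This factor absorbs the growth $e^{\lambda T}$ caused by the logarithmic divergence of $\int|x|^{-3}\dd x$. We do not know whether the necessary condition $Nr_N^2\to\infty$ is also sufficient.

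If one asks only for weak convergence of the empirical measure, our results leave a gap. Convergence holds for $\gamma<\frac12$ and fails for $\gamma>1$. We expect it for all $\gamma<1$, where the electromagnetic contribution $1/(Nr_N)$ to the mass of a particle tends to zero, but we have not proved this. Our argument treats the displacement of each particle within its tolerance as arbitrary. This is affordable only while the typical displacement, of size $N^{-1/2+o(1)}$, is below the radius. For smaller radii one would need information on the distribution of impact parameters under the interacting dynamics, of the kind obtained for the electrostatic problem and short times in \cite{HL}.

\end{document}
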